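# Undecidability of the Exponent for Set Systems with a Fixed List of Intersection Sizes

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper considers $(n,k,L)$-systems, which are families of $k$-subsets of an $n$-set whose pairwise intersection sizes lie in a list $L$. The problem of Deza, Erdős and Frankl asks how the largest size $m(n,k,L)$ of such a family grows with $n$.

We show that this problem has no algorithmic solution, even for one fixed list. There is a finite set $L$ for which no algorithm, given $k$, decides whether $m(n,k,L)=n^{4-o(1)}$. For the same $L$, the growth exponent is not eventually periodic in $k$, and it approaches $4$ from below with no computable bound on the gap.

Part of the converse resembles the block cover method of Liu and Tuninetti for pliable index coding. From the sizes of the blocks alone, we prove that certain small sets of coordinates must decode an entire codeword. This forces every nearly extremal family to carry a group action, in which $k$ plays the role of the input to a counter machine. Achievability uses linear codes over the group ring of an amenable group.

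## I. Introduction

### A. Motivation

An $(n,k,L)$-system is a binary constant weight code with a prescribed set of distances. Deza, Erdős and Frankl [2] began the study of its maximum size $m(n,k,L)$ for fixed $k$ and $L$. The first quantity to determine is the *exponent*
$$\alpha(k,L):=\limsup_{n\to\infty}\frac{\log m(n,k,L)}{\log n}.$$
For classical lists it depends on $k$ in a simple way. If $L=\{0,\dots,s-1\}$, it equals $s$. If $L=\{0,\ell\}$, it equals $2$ when $\ell$ divides $k$, and $1$ otherwise. One may hope for a divisibility rule for every list, or at least for an algorithm. We show that neither exists.

### B. Past Work on $(n,k,L)$-Systems

The bound $\alpha(k,L)\le |L|$ follows from [2]. Füredi [3] related the problem to intersection-closed families and obtained a finite test for $m(n,k,L)=O(n)$. Frankl [4] showed that every rational number at least $1$ is an exponent. Frankl, Ota and Tokushige [5] found the exponents for $k\le12$, apart from two cases. See [6] for a survey.

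Recently, Kupavskii and Terekhov [7] connected the exponent to almost entropic matroids. Shimizu and Tokushige [8] refuted two of their conjectures using the large Witt design. Tokushige [9] disproved Füredi's conjecture that the exponent exceeds the rank of the best intersection-closed family minus one. These counterexamples rule out particular descriptions of the exponent, but not an algorithm for it.

In information theory, Kühne and Yashfe [10] encoded word problems in matroids, and Yashfe [11] proved that recognizing almost entropic matroids is undecidable. There the input specifies all the dependencies. A list $L$ specifies only the sizes of the closed sets, and for fixed $L$ the whole input is one integer.

### C. Contributions

We construct a list $L$ for which the equation $\alpha(k,L)=4$ is undecidable. The converse combines two methods.

*Block Cover Method.* Liu and Tuninetti [1] study everything that a user can eventually decode. The resulting sets, called blocks, have intersections that avoid certain sizes. From this they prove, without identifying the user, that some user decodes all messages. We borrow their terminology and prove a similar statement for Füredi's intersection-closed families. Our existence proof is a polynomial identity, and it lets a list of sizes enforce a finite set of decoding rules for unboundedly many values of $k$.

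*Geometric Method.* The decoding rules force a group action. Encoding a group by collinear triples, and recovering it with the three-line theorem, are ideas from [10], [11]. We add a counter of arbitrary length all of whose proper flats have bounded size. This is what keeps $L$ fixed.

### D. Paper Organization

Section II gives the model and three known facts, and Section III states the results. Section IV constructs $L$. Sections V and VI prove achievability and the converse. Section VII concludes, and the Appendix proves a lemma on groups.

### E. Notation

We write $[k]=\{1,\dots,k\}$ and $[u,v]=uvu^{-1}v^{-1}$. Asymptotic notation refers to $n\to\infty$ with $k$ and $L$ fixed.

## II. System Model

A *block cover* on $[k]$ is a family of subsets, called *blocks*, that contains $[k]$ and is closed under intersection. It is an *$L$-cover* if every proper block has size in $L$. Let $\mathrm{cl}(S)$ be the smallest block containing $S$. We say that $S$ *generates* if $\mathrm{cl}(S)=[k]$. A block is *principal* if it is the closure of one point.

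A $k$-partite family can be viewed as a code in $[n]^k$. The *agreement set* of two codewords is the set of coordinates where they coincide. If all agreement sets are blocks, a user who knows the coordinates in $S$ can decode those in $\mathrm{cl}(S)$.

**Fact 1** (Füredi [3]). *For every $k$ there is $c_k>0$ such that every $(n,k,L)$-system $\mathcal F$ has a $k$-partite subfamily of size at least $c_k|\mathcal F|$ whose agreement sets, together with $[k]$, form an $L$-cover.*

A polymatroid $h$ on a finite set is *almost entropic* if it is a limit of positive multiples of joint entropy functions. We call $h(S)$ the *rank* of $S$. The sets $\langle S\rangle=\{p:h(S\cup\{p\})=h(S)\}$ are the *flats*. They are closed under intersection.

**Fact 2** (Three-line theorem; from [12, Lemma 5], see [11, Sec. 3]). *Let $S_1,S_2,S_3$ be sets of rank $2$ in an almost entropic polymatroid. Suppose any two have joint rank $3$ and all three have joint rank $4$. Then some almost entropic extension has an element of rank $1$ in $\langle S_1\rangle\cap\langle S_2\rangle\cap\langle S_3\rangle$.*

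A *Conway map* is a map $T:\mathbb Z\to\mathbb Z$ with $T(1)=1$ and $T(t)=\rho_i t$ for $t\equiv i \pmod M$, where $\rho_0,\dots,\rho_{M-1}$ are positive rationals. Let $U$ be the set of integers whose orbit under $T$ reaches $1$.

**Fact 3** (Conway [13]). *For every recursively enumerable $W\subseteq\mathbb N$ there are a Conway map and an integer $c\ge3$ such that $c\,2^\nu\in U$ if and only if $\nu\in W$.*

To get this form, take a counter machine that halts exactly on $W$ and clears its counters before halting. Store the counters as exponents of primes, with the input as the exponent of $2$. Mark each non-halting state by a further prime factor, using $c$ for the initial state. Each step then multiplies by a rational that depends only on the residue modulo the product $M$ of these primes. Put $\rho_i=1$ on all other residues.

## III. Main Results and Discussion

Fix a Conway map. Section IV attaches to it a finite list $L$ and an increasing arithmetic progression $(k_t)$. Throughout, $t\ge3$.

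### A. Achievability

**Proposition 1.** *If $t\notin U$, then $m(n,k_t,L)\ge n^{4-o(1)}$.*

The proof is in Section V.

### B. Converse

**Theorem 1.** *For every $t$ we have $m(n,k_t,L)=O(n^4)$. If $t\in U$, then $\alpha(k_t,L)<4$.*

The proof is in Section VI.

### C. Undecidability

Fact 3, Proposition 1 and Theorem 1 together give our main result.

**Theorem 2.** *For every recursively enumerable $W\subseteq\mathbb N$ there are a finite list $L$ and positive integers $\beta,\gamma$ such that, for $k=\beta+\gamma 2^\nu$,*
$$m(n,k,L)=n^{4-o(1)}\ \text{ if }\nu\notin W,\qquad \alpha(k,L)<4\ \text{ if }\nu\in W.$$

**Corollary 1.** *There is a finite list $L$ with the following properties.*

1. *No algorithm decides, given $k$, whether $\alpha(k,L)=4$. In particular, $\alpha(k,L)$ is not eventually periodic in $k$.*
2. *For every computable $\varepsilon:\mathbb N\to\mathbb Q_{>0}$ there is a $k$ with $4-\varepsilon(k)<\alpha(k,L)<4$.*

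*Proof.* Take $W$ undecidable. Part 1 is immediate.

For Part 2, call a code $\mathcal K\subseteq[q]^k$, $q\ge2$, *good* if its agreement sets are blocks of an $L$-cover. Direct powers of a good code are good. By Fact 1, $\alpha(k,L)$ is therefore the supremum of $\log|\mathcal K|/\log q$ over good codes. So the inequality $\alpha(k,L)>4-\varepsilon(k)$, when true, can be confirmed by a finite search. If Part 2 failed, this would enumerate the complement of $W$. ∎

**Remark 1.** The list depends on the machine but not on its input. Corollary 1 thus excludes every effective criterion for the value of the exponent, even one designed separately for each list.

## IV. Construction of the List $L$

### A. Words

**Lemma 1.** *There are finitely many letters, including $x,\lambda,\varphi$, and finitely many relators with the following properties, where $z_t=[\varphi,x^t\lambda x^{-t}]$.*

1. *If $t\in U$, then $z_t=1$ in every group satisfying the relations.*
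2. *Some amenable group $G$ satisfies the relations, and in $G$ the elements $x$ and $z_t$, for all $t\notin U$, have infinite order.*

The proof is in the Appendix.

Add a letter $\omega$, intended to equal $x^{-t}$, and put $z=[\varphi,\omega^{-1}\lambda\omega]$. Treat formal inverses as letters, and add the relator $\ell\ell^{-1}$ for every letter $\ell$. Let $\Sigma$ be the finite set of all prefixes of the relators and of $z$. It contains every letter and the empty word $e$.

### B. Colors and Rules

The *special colors* are:

- three *probes* $o_1,o_2,o_3$;
- $b_1,b_2,b_3$ and $r^*$;
- $u_{ij}$ for $u\in\Sigma$ and distinct $i,j\in[3]$, where $e_{ij}=e_{ji}$.

The eleven *ordinary colors* are $A^1,A^2,A^3,P^1,P^2,P^3,Q^1,Q^2,Q^3,Q^4$ and $R^\circ$. The eleven *classes* are the first ten of these together with $R=R^\circ\cup\{r^*\}$. We put
$$A^4=A^1,\qquad P^4=P^1,\qquad (d_1,d_2,d_3)=(b_1,e_{12},e_{13}).$$

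A colored set is *admissible* if it has at most one element of each special color and obeys the following rules.

*Decoding rules.* Here $X,Y\Rightarrow Z$ means that a set with elements of $X$ and of $Y$ also has an element of $Z$.

- **[D1]** Any two of $b_i,b_j,u_{ij}$ imply the third.
- **[D2]** $u_{ij},v_{jl}\Rightarrow(uv)_{il}$ whenever $u,v,uv\in\Sigma$ and $\{i,j,l\}=[3]$. Also $u_{23}\Rightarrow e_{23}$ for every relator $u$.
- **[D3]** Both $s,X\Rightarrow Y$ and $s,Y\Rightarrow X$ hold when $(s;X,Y)$ is one of
$$(b_2;A^i,P^i),\quad (b_2;A^1,R),\quad (b_3;A^i,Q^i),\qquad i\in[4],$$
$$(d_i;A^i,A^{i+1}),\quad (d_i;P^i,P^{i+1}),\quad (d_i;Q^i,Q^{i+1}),\qquad i\in[3].$$
- **[D4]** $e_{23},R\Rightarrow Q^4$, and $x_{23},R^\circ\Rightarrow Q^1$, and $\omega_{23},r^*\Rightarrow Q^1$.

*Basis rules.* The set has no four distinct elements in any of these patterns.

- **[B1]** The three probes and any other element.
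- **[B2]** $(b_1,e_{23},z_{23},r^*)$.
- **[B3]** Four elements of one class; or two elements of one class and two of $b_2,b_3,d_1,d_2,d_3$; or one element of a class and $b_1,b_2,b_3$.
- **[B4]** $(b_1,b_3,A^i,P^i)$, $(b_1,b_3,A^1,R)$ or $(b_1,b_2,A^i,Q^i)$ for $i\in[4]$; or $(b_2,b_3,A^i,A^{i+1})$ for $i\in[3]$.

The *type* of a colored set is its vector of color counts. Admissibility depends only on the type. By B3, the set $\mathcal T$ of admissible types is finite, with all entries at most $3$.

### C. Weights

For a vector $w$ of positive integer weights on the colors, let
$$L:=\{w\cdot\chi:\chi\in\mathcal T\}.$$
Suppose distinct types in $\mathcal T$ have distinct weights. Each proper block $C$ of an $L$-cover then has a unique $\chi(C)\in\mathcal T$ with $w\cdot\chi(C)=|C|$. Define integer vectors $\mu(B)$, for proper blocks $B$, recursively by
$$\chi(C)=\sum_{B\subseteq C}\mu(B),\tag{1}$$
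where the sum runs over blocks. By induction, $w\cdot\mu(B)$ is the number of points with closure $B$.

**Lemma 2.** *Let $\sigma$ be the number of special colors. There are weights, injective on $\mathcal T$, such that:*

- **[W1]** *Every color other than a probe weighs more than $w_o:=w_{o_1}+w_{o_2}+w_{o_3}$.*
- **[W2]** *Modulo $2^\sigma$, the ordinary weights are $0$ and the special weights are $1,2,4,\dots,2^{\sigma-1}$.*
- **[W3]** *In every $L$-cover, on any number of points, $\mu(B)=0$ for every proper block $B$ that is not principal.*

*Proof.* Choose a positive real vector $\theta$ that satisfies W1 and has rationally independent entries. For large $N$, take $w=N\theta+O(1)$ in the residue classes of W2. Then W1 holds and $w$ is injective on $\mathcal T$. The ratio of $\max L$ to the smallest gap in $L$ is at most some $\kappa$ independent of $N$.

Fix a proper block $B$ and a block $C\subseteq B$. Two distinct blocks minimal above $C$ intersect exactly in $C$, so at most $\kappa$ of them lie in $B$. A chain of proper blocks has at most $|\mathcal T|$ members. Hence $B$ contains at most $(\kappa+1)^{|\mathcal T|}$ blocks.

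By (1), $\mu(B)$ therefore lies in a finite set of integer vectors that depends neither on $N$ nor on the cover. For large $N$, no nonzero vector in this set is orthogonal to $w$. If $B$ is not principal, then $w\cdot\mu(B)=0$, and so $\mu(B)=0$. ∎

Fix such weights. Let $E_t$ be a colored set with one element of each special color and $t+1$ elements in each class. We define $k_t$ as its total weight.

## V. Linear Codes over a Group Ring: Proof of Proposition 1

Let $t\notin U$. Take $G$ from Lemma 1 and set $\omega=x^{-t}$. We assign to each element of $E_t$ a linear form in $X_1,\dots,X_4\in\mathbb Z[G]$. First, let
$$b_i=X_i,\qquad u_{ij}=X_i-uX_j,\qquad o_i=X_i-iX_4,$$
taking $i<j$ for $e_{ij}$.

Let $\eta_{i,j}$, for $i\in[3]$ and $j$ modulo $t+1$, be integer parameters. For $i\in[4]$ and $0\le j\le t$, put
$$a^i_j=X_4+\sum_{l<i}\eta_{l,j+1}d_l+\sum_{i\le l\le3}\eta_{l,j}d_l,$$
$$p^i_j=a^i_j-X_2,\qquad q^i_j=a^i_j-x^jX_3,\qquad r_j=a^4_j-x^jX_2.$$
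These are the elements of $A^i,P^i,Q^i,R$, with $r^*=r_t$. Note that $a^4_j=a^1_{j+1}$ and $p^4_j=p^1_{j+1}$, with subscripts modulo $t+1$.

We claim that, for suitable $\eta$, the forms vanishing at any given $X\ne0$ make up an admissible set.

*Decoding rules.* D1 is clear, and D2 follows from $u_{ij}+u\,v_{jl}=(uv)_{il}$ and the relations of $G$. In each case of D3, corresponding elements of the two classes differ by a multiple of $s$. D4 follows from
$$r_j+x^je_{23}=q^4_j,\qquad r_j+x^jx_{23}=q^1_{j+1}\ \ (j<t),\qquad r_t+x^t\omega_{23}=q^1_0 .$$

*Basis rules.* We must show that the four forms of a pattern vanish together only at $X=0$.

If the probes vanish, then $X_i=iX_4$ for $i\in[3]$. If some $b_i$ also vanishes, then $X=0$. If $u_{ij}$ vanishes, then $iX_4=j\,uX_4$. This gives $X_4=0$, because $u$ permutes coefficients and $i\ne j$.

In B2 we get $X_1=0$ and $X_2=X_3=zX_3$. Since $z$ has infinite order and $X_3$ has finite support, $X_3=0$. Then $r^*=0$ gives $X_4=0$.

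All remaining patterns have coefficients in $\mathbb Z[x]$. As $\mathbb Z[G]$ is a free $\mathbb Z[x^{\pm1}]$-module, it suffices that their determinants be nonzero. We check that, after setting $x=1$, each determinant is a nonzero polynomial in $\eta$.

At $x=1$, an element of a class is $X_4$ plus a *position* in the span of $X_1,X_2,X_3$. Distinct elements of one class involve disjoint triples of parameters, and $d_1,d_2,d_3$ is a basis of this span. So their positions can be prescribed arbitrarily. This settles B3 and the rest of B1.

In the first three patterns of B4, the determinant is, up to sign, a difference of $X_2$- or $X_3$-coefficients. It equals $\pm1$ if both elements are built from the same form $a^i_j$, and it is nonconstant otherwise. In the last pattern it is a difference of $X_1$-coefficients, which are the sums of two different triples of parameters.

Choosing $\eta$ outside the zeros of finitely many polynomials proves the claim.

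*The family.* Let $K\subset G$ be the finite set of group elements that occur in the forms, and fix $\varepsilon>0$. By amenability there is a finite nonempty $\Phi\subset G$ with $|K\Phi|\le(1+\varepsilon)|\Phi|$. Let each $X_i$ have support $\Phi$ and coefficients in $[N]$. There are $N^{4|\Phi|}$ such tuples $X$. Each form takes at most $(CN)^{(1+\varepsilon)|\Phi|}$ values on them, with $C$ independent of $N$.

Associate with $X$ the $k_t$-set
$$\{(p,l,p(X)):p\in E_t,\ 1\le l\le w_{\mathrm{color}(p)}\}.$$
By the claim applied to $X-X'$, the sets of two distinct tuples have intersection size in $L$. Taking $N$ maximal with $k_t(CN)^{(1+\varepsilon)|\Phi|}\le n$ gives $m(n,k_t,L)=\Omega(n^{4/(1+\varepsilon)})$. ∎

## VI. Block Cover Converse: Proof of Theorem 1

In this section $k=k_t$.

### A. Converse Main Ingredient 1: Block Cover

Consider an $L$-cover on $[k]$ in which no set of at most three points generates. Define $\tau=\chi([k])$ as the sum of $\mu(B)$ over all proper blocks. Every point has proper closure, so $w\cdot\tau=k$. By W3, every block $C$, including $[k]$, satisfies
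$$\chi(C)=\sum_{B\text{ principal}}\mu(B)\,\mathbf 1[B\subseteq C].\tag{2}$$

Part 2 of the next lemma supplies our special users, who decode everything.

**Lemma 3.** *In such a cover:*

1. *$\tau_s=1$ for every special color $s$.*
2. *Every block of size greater than $w_o$ generates after adding at most three points.*
3. *Some four points generate.*

*Proof.* Let $B_0$ be a block that does not generate after adding any three points. We first show:

> (∗) A polynomial $F$ of degree at most $3$ that vanishes at $\chi(C)$ for all proper blocks $C\supseteq B_0$ also vanishes at $\tau$.

Substitute (2) into $F$. For all blocks $C\supseteq B_0$ we obtain
$$F(\chi(C))=\sum_D \beta_D\mathbf 1[D\subseteq C].$$
Here each $D$ is the closure of $B_0$ and at most three points, so it is proper. If $D$ were minimal with $\beta_D\neq0$, then $F(\chi(D))=\beta_D\ne0$, contrary to the hypothesis. So all $\beta_D$ vanish, which proves (∗).

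Apply (∗) with $B_0=\mathrm{cl}(\emptyset)$ and $F=\chi_s(\chi_s-1)$. It gives $\tau_s\in\{0,1\}$ for special $s$. Since $w\cdot\tau=k\equiv2^\sigma-1\pmod{2^\sigma}$, W2 gives Part 1.

By B1, the polynomial $\chi_{o_1}\chi_{o_2}\chi_{o_3}$ vanishes on every admissible type of weight greater than $w_o$. It equals $1$ at $\tau$. So (∗) gives Part 2.

Finally, $\tau_{b_1}=1$, so there is a minimal block $B$ with $\mu_{b_1}(B)\ne0$. It is principal and has $\chi_{b_1}(B)\ne0$. Hence $|B|>w_o$ by W1, and Part 2 gives Part 3. ∎

In every $L$-cover on $[k]$, therefore, some set of at most four points generates. The code in Fact 1 then has at most $n^4$ words. This proves $m(n,k,L)=O(n^4)$.

**Lemma 4.** *Suppose $\alpha(k,L)=4$. Then there is an almost entropic polymatroid on a colored set $E$ such that:*

1. *$E$ has no probes, one element of every other special color, and total weight $k-w_o$.*
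2. *Every element has rank $1$, and every flat of rank less than $4$ is admissible.*

*Proof.* Fact 1 gives a sequence of codes of size $n^{4-o(1)}$. Let $Z$ be a uniformly random codeword. Pass to a subsequence on which the $L$-cover is constant and $H(Z_S)/\log n$ converges to some $h(S)$ for every $S\subseteq[k]$. Points have rank at most $1$, and $h([k])=4$.

Since $Z_S$ determines $Z_{\mathrm{cl}(S)}$, every flat of $h$ is a block. So the flats themselves form an $L$-cover, in which no three points generate. We work with this cover.

By Lemma 3(2), a flat of rank less than $1$ has size at most $w_o$. By W1, its type involves only probes.

Let $c$ be a color other than a probe, and let $B$ be a principal flat. If $h(B)<1$, then (1) gives $\mu_c(B)=0$. If $h(B)=1$, every smaller flat has rank less than $1$, so $\mu_c(B)=\chi_c(B)\ge0$.

For each principal flat $B$ of rank $1$, choose a point with closure $B$. For each such color $c$, put $\mu_c(B)$ copies of this point, colored $c$, into $E$. By (2), each flat $C$ accounts for exactly $\chi_c(C)$ elements of color $c$. Deleting probes preserves admissibility, which gives Part 2. Part 1 follows from Lemma 3(1) and $w\cdot\tau=k$. ∎

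In particular, any four elements of $E$ in a pattern of B2–B4 have rank $4$.

### B. Converse Main Ingredient 2: Triangles and Fans

All elements below have rank $1$. A set is *independent* if its rank equals its size. In geometric statements we identify two elements whose joint rank is $1$.

For independent $u,v$, an *edge on $uv$* is an element of $\langle u,v\rangle$ that is independent of $u$ and independent of $v$. For independent $u,v,v'$, a *triangle* is a triple of edges on $uv,vv',uv'$ with joint rank $2$.

**Lemma 5** (cf. [11, Sec. 3]).

- **[T1]** *Two edges of a triangle determine the third.*
- **[T2]** *Let $u,v,v',u'$ be independent. Suppose that triangles on $uvv'$ and $u'vv'$ share their edge on $vv'$. Then, in an almost entropic extension, some edge on $uu'$ completes the given edges to triangles on both $uvu'$ and $uv'u'$.*

*Proof.* Edges forming a tree are independent, because together with one vertex they span all its vertices.

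For T1, the closure of the two edges and the flat spanned by the third pair of vertices both have rank $2$. Their union has rank $3$, so their intersection has rank at most $1$.

For T2, let $S_1=\{u,u'\}$. Let $S_2$ consist of the edges on $uv,vu'$, and $S_3$ of the edges on $uv',v'u'$. The sets $S_1\cup S_2$ and $S_1\cup S_3$ have rank $3$, and all three sets together have rank $4$. The set $S_2\cup S_3$ contains a spanning tree and lies in the closure of $S_2$ and the shared edge, so it has rank $3$.

Fact 2 gives an element in all three closures. It is independent of $u$ and of $u'$, because each of these is independent of $S_2$. So it is the required edge. ∎

Take the polymatroid of Lemma 4. Apply T2 repeatedly and pass to the union of the resulting finite extensions. We may then assume that the edge in T2 always exists. By T1, if six edges on four independent vertices form triangles on three of the triples, they also do so on the fourth.

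By B3, applied with $r^*$, the elements $b_1,b_2,b_3$ are independent. By D1, $u_{ij}$ is an edge on $b_ib_j$. By D2, $(u_{ij},v_{jl},(uv)_{il})$ is a triangle when $u,v,uv\in\Sigma$, and $u_{23}=e_{23}$ for relators $u$. By B2, $z_{23}\neq e_{23}$.

An *apex* is an element $a$ with $h(a,b_1,b_2,b_3)=4$. A *fan* at $a$ is a triple $f=(f_1,f_2,f_3)$, where $f_i$ is an edge on $ab_i$ and each $(f_i,e_{ij},f_j)$ is a triangle. By T1, a fan at $a$ is determined by any one of its edges. By T2, any triangle $(f_2,e_{23},f_3)$ on $ab_2b_3$ extends to a fan.

**Lemma 6.** *Suppose a fan exists. Then there is a group $\Gamma$, generated by the letters, that satisfies the relations and in which $z\ne1$. It acts freely on the right on a set $\Pi$ of edges on $b_2b_3$, with the following property.*

*Let $a$ be an apex and $\ell$ a letter. Let $p,r$ be edges on $ab_2$, and let $q,q'$ be edges on $ab_3$. If*
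$$(p,\pi,q),\qquad(r,e_{23},q),\qquad(r,\ell_{23},q')$$
*are triangles, then $\pi\in\Pi$ and $(p,\pi\ell,q')$ is a triangle.*

*Proof.* Throughout, $\{i,j,l\}=[3]$.

*Letters act on fans.* Apply T2 to $(f_i,e_{il},f_l)$ and $(e_{il},\ell_{lj},\ell_{ij})$. We get an edge $f'_j$ on $ab_j$ such that $(f_i,\ell_{ij},f'_j)$ and $(f_l,\ell_{lj},f'_j)$ are triangles. The triangles
$$(f_i,\ell_{ij},f'_j),\qquad(f_i,\ell_{il},f'_l),\qquad(\ell_{ij},e_{jl},\ell_{il})$$
force the triangle $(f'_j,e_{jl},f'_l)$. So $f'$ is a fan, which we call $f\ell$. For a word $u$, define $fu$ letter by letter.

*The action is free.* We claim that each word $u$ has edges $\bar u_{ij}$ such that $(f_i,\bar u_{ij},(fu)_j)$ is a triangle for every fan $f$ at every apex. For the empty word take $e_{ij}$.

For $u\ell$, apply T2 to $(f_i,\bar u_{ij},(fu)_j)$ and $((fu)_j,\ell_{jl},(fu\ell)_l)$. The new edge on $b_ib_l$ forms a triangle with $\bar u_{ij}$ and $\ell_{jl}$. By T1 it does not depend on the fan or the apex, which proves the claim. The same induction gives $\bar u_{ij}=u_{ij}$ for $u\in\Sigma$.

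By T1, a word $u$ fixes some fan if and only if $\bar u_{23}=e_{23}$, and then it fixes all fans. Thus the relators, including the words $\ell\ell^{-1}$, act trivially, and $z$ does not. The letters generate a group $\Gamma$ acting freely on the fans.

*The action on ratios.* Let $f$ be a fan at $a$ and $p$ an edge on $ab_2$. If $(p,\pi,f_3)$ is a triangle, call $\pi$ the *ratio* of $(p,f)$. Let $\Pi$ be the set of all ratios.

Apply T2 to $(p,\pi,f_3)$ and $(f_1,e_{13},f_3)$. We get an edge $\pi'$ on $b_1b_2$ with triangles $(p,\pi',f_1)$ and $(\pi',e_{13},\pi)$. Next apply T2 to $(p,\pi',f_1)$ and $(f_1,\bar u_{13},(fu)_3)$. We find that $(p,fu)$ has a ratio $\pi''$, and that $(\pi',\bar u_{13},\pi'')$ is a triangle.

By T1, $\pi'$ depends only on $\pi$, and $\pi''$ depends only on $\pi$ and $u$. So $\pi u:=\pi''$ defines an action of $\Gamma$ on $\Pi$. If $\pi u=\pi$, then $(fu)_3=f_3$ by T1, and hence $u=1$.

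For the stated property, extend $(r,e_{23},q)$ to a fan $f$. Then $\pi$ is the ratio of $(p,f)$, and $q'=(f\ell)_3$ by T1. ∎

### C. Proof of Theorem 1

Assume $\alpha(k,L)=4$, and take $E$ from Lemma 4. We show that $t\notin U$.

*Step 1: the classes are matched.* By B3, every element of a class is an apex. B3 also gives:

> (†) A flat of $E$ spanned by one element of a class and two of $b_2,b_3,d_1,d_2,d_3$ contains at most one element of each class.

Let $(s;X,Y)$ be a triple in D3. For $a\in X$, the flat $\langle s,a\rangle$ contains exactly one $a'\in Y$. It equals $\langle s,a'\rangle$, since both have rank $2$. By symmetry, $a\mapsto a'$ is a bijection from $X$ to $Y$.

All classes thus have the same size. By the total weight of $E$, this size is $t+1$.

For $a\in A^i$, denote its partners by $p(a)\in P^i$ and $q^i(a)\in Q^i$. For $a\in A^1$ there is also $r(a)\in R$. By B3 and B4, $p(a)$ and $r(a)$ are edges on $ab_2$, and $q^i(a)$ is an edge on $ab_3$.

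*Step 2: moving the apex.* Let $i\in[3]$, and let $a\in A^i$ be matched with $a'\in A^{i+1}$. By B4, the elements $a,a',b_2,b_3$ are independent. So $d_i$ is an edge on $aa'$.

By D3, $\langle d_i,p(a)\rangle$ contains an element of $P^{i+1}$. Both this element and $p(a')$ lie in $\langle a,d_i,b_2\rangle$, so they coincide by (†). Hence $(p(a),d_i,p(a'))$ is a triangle. Likewise, $(q^i(a),d_i,q^{i+1}(a'))$ is a triangle.

By T2, a single edge $\pi$ on $b_2b_3$ gives the triangles
$$(p(a),\pi,q^i(a))\quad\text{and}\quad(p(a'),\pi,q^{i+1}(a')).$$

Composing the matchings for $i=1,2,3$ gives a permutation $a\mapsto a^+$ of $A^1$. By T1, the three moves starting from $a$ use the same edge, which we call $\pi(a)$. Thus
$$(p(a),\pi(a),q^1(a))\quad\text{and}\quad(p(a^+),\pi(a),q^4(a^+))$$
are triangles.

*Step 3: multiplying.* Put $\ell=\omega$ if $r(a^+)=r^*$, and $\ell=x$ otherwise. By D4, and by (†) for $\langle a^+,b_2,b_3\rangle$, the triples
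$$(r(a^+),e_{23},q^4(a^+))\quad\text{and}\quad(r(a^+),\ell_{23},q^1(a^+))$$
are triangles. In particular a fan exists. Lemma 6 and T1 give
$$\pi(a^+)=\pi(a)\,\ell.$$

*Step 4: counting.* The permutation of $A^1$ may have several cycles, but their lengths sum to $t+1$. Exactly one step in all these cycles uses $\omega$.

The action of $\Gamma$ is free. So the cycle containing that step, of length $j_0$, gives $x^{j_0-1}\omega=1$. Every other cycle, of length $j$, gives $x^j=1$. Together these give $\omega=x^{-t}$.

Hence $z_t=z\ne1$ in $\Gamma$. By Lemma 1(1), $t\notin U$. ∎

## VII. Conclusion and Future Works

We showed that the exponent of $(n,k,L)$-systems cannot be determined algorithmically, already for one fixed list. The existence of special users turned constraints on block sizes into decoding rules, and these rules made $k$ the input to a computation.

The following questions are not settled here.

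- Linear growth is decidable [3], while exponent $4$ is not. What happens at exponents $2$ and $3$ for a fixed list?
- Our list is large. How small can $|L|$ be in Corollary 1?
- Our result concerns the exact value of $\alpha(k,L)$. Can the exponent be approximated to any given accuracy?

## Appendix: Proof of Lemma 1

Encoding residue-class machines in groups is classical; see [14]. We give a direct construction because we need both an amenable model and the special form of $z_t$.

The letters are $x,\lambda,\varphi$, together with $y_i,s_i$ for $0\le i<M$. Put $\lambda_t=x^t\lambda x^{-t}$ and $\psi_i=\varphi^{-1}y_i^{-1}\varphi y_i$. The numbers $\rho_i i$ and $\rho_iM$ are integers. The relations are $[\varphi,\lambda_1]=1$ and, for every $i$,
$$[s_i,x^M]=[x^{-M}s_i,\lambda_i]=[\psi_i,s_i]=[\psi_i,\lambda_i]=1,$$
$$y_ix^My_i^{-1}=x^{\rho_iM},\qquad y_i\lambda_iy_i^{-1}=\lambda_{\rho_i i}.$$

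*Part 1.* Let $t=i+Mj$. The first two displayed relations give $\lambda_t=s_i^j\lambda_is_i^{-j}$. By the next two, $\psi_i$ commutes with $\lambda_t$. The last two give $y_i\lambda_ty_i^{-1}=\lambda_{T(t)}$.

If $\varphi$ commutes with $\lambda_{T(t)}$, then $y_i^{-1}\varphi y_i$ commutes with $\lambda_t$. So does $\varphi=y_i^{-1}\varphi y_i\psi_i^{-1}$. Backward induction along an orbit ending at $1$ proves Part 1.

*Part 2.* Let $G$ be generated by the following permutations of the pairs $(u,v)\in\mathbb Q\times\mathbb Z$:

- $x$ adds $1$ to $u$, and $y_i$ multiplies $u$ by $\rho_i$;
- $s_i$ adds $M$ to $u$ if $u\in i+M\mathbb Z$;
- $\lambda$ adds $1$ to $v$ if $u=0$;
- $\varphi$ negates $v$ if $u\notin U$.

Each fixes the pairs that fail its condition.

An integer $t$ lies in $U$ exactly when $T(t)$ does. So $\psi_i$ fixes every pair with $u\in i+M\mathbb Z$, and therefore commutes with $s_i$ and $\lambda_i$. The other relations are immediate. The element $x$ has infinite order. For $t\notin U$, so does $z_t=\lambda_t^{-2}$.

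It remains to prove amenability. The kernel of the action on $\mathbb Q$ lies in a power of the infinite dihedral group, so it is metabelian. In the image, let $H$ be the normal closure of $x$ and the $s_i$. The quotient by $H$ is abelian. The group $H$ is generated by translations and by maps that shift a single coset $u_0+c\mathbb Z$ by $c$.

Take finitely many of these generators. Choose $\delta>0$ such that all their translation lengths, and all their $u_0$ and $c$, lie in $\delta\mathbb Z$. On $\delta\mathbb Z$ they commute with some translation by $D\delta$, $D\ge1$. Outside $\delta\mathbb Z$ they act as translations by multiples of $\delta$.

They therefore generate a subgroup of $(\mathbb Z^D\rtimes S_D)\times\mathbb Z$, which is virtually abelian. Amenability is preserved by directed unions and extensions, so $H$ and $G$ are amenable. ∎
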